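# A Hasse–Arf theorem with differential values for arbitrary henselian valued fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a henselian valued field of residue characteristic $p>0$, of any characteristic and any rank. Let $V$ be a Galois representation whose wild monodromy is finite and defectless. We prove that the product of the refined Swan conductors of $V$ is defined over $K$. In particular, the Swan conductor of $V$ lies in the value group of $K$. For discrete valuations this strengthens Xiao's Hasse–Arf theorem and settles the case of mixed characteristic $(0,2)$, which he left open.

## 1. Introduction

### 1.1. Previous results

Let $K$ be a complete discretely valued field whose residue field $F$ has characteristic $p$. Abbes and Saito [AS] defined a non-logarithmic and a logarithmic ramification filtration, and hence Artin and Swan conductors.

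* In equal characteristic, Xiao [X1] identified these conductors with differential conductors, and the Artin conductor with Borger's [B]. He deduced that they are integers and that the wild graded pieces are elementary abelian.
* In mixed characteristic, Xiao [X2] proved that the Artin conductor is an integer if $K$ is not absolutely unramified. Saito [S4] later reduced the non-logarithmic filtration to the classical one for every $K$.
* For the Swan conductor in mixed characteristic, [X2] proves integrality when $p>2$. When $p=2$ it gives only $\mathrm{Sw}\in\frac12\mathbb Z$. Kato and Saito [KS] proved integrality for characters of degree one, for all $p$.
* Saito [S1, S2] attached to each character of a logarithmic graded piece a differential form with coefficients in $\bar F$, its *refined Swan conductor*. For representations of degree one it is defined over $F$ [KS]. Kato [K1] and Hu [Hu] proved rationality of the product of these forms for extensions with ramification index one and purely inseparable monogenic residue extension.

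For non-discrete valuations, upper ramification groups were defined by Saito [S3] and by Kato and Thatte [KT]. Hasse–Arf statements are known in special cases, such as extensions of degree $p$ [KT, §1.4] and the rank two valuations arising from curves [K2, Hub].

### 1.2. Notation

Valuations are nontrivial, written additively, and of residue characteristic $p$. For a valued field $K$ with value group $\Gamma_K$ and residue field $F$, put
$$\tilde K=\bigoplus_{\gamma\in\Gamma_K}\{v\ge\gamma\}/\{v>\gamma\}.$$
Write $\tilde a$ for the initial form of $a\in K^\times$. The ring $\tilde K$ is a domain of characteristic $p$. Its nonzero homogeneous elements are invertible, so graded $\tilde K$-modules are free. Separability and pure inseparability for such rings refer to their fraction fields.

The module of absolute differentials $\Omega_{\tilde K}$ is $\Gamma_K$-graded, and its degree zero part is the usual $\Omega_F(\log)$. For a discrete valuation, $\tilde K=F[\tilde\pi^{\pm1}]$ and $\Omega_F(\log)=\Omega_F\oplus F\,d\log\tilde\pi$.

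Now let $K$ be henselian, with algebraic closure $C$. A finite extension $L/K$ is *defectless* if $[\tilde L:\tilde K]=[L:K]$, that is, if $ef=[L:K]$. This property passes to subextensions and is preserved by tame base change. It holds for all finite separable extensions when the valuation is discrete.

Let $K^t$ be the maximal tame extension and $P=\mathrm{Aut}(C/K^t)$ the wild inertia group. We use the following standard facts.

* The group $P$ is pro-$p$, and $\tilde C$ is purely inseparable over $\tilde K^t$. In particular $P$ acts trivially on $\tilde C$.
* The ring $\tilde K^t$ is separable over $\tilde K$, its ring of Galois invariants is $\tilde K$, and $\Omega_{\tilde K^t}=\tilde K^t\otimes\Omega_{\tilde K}$.

We call $K$ *tamely closed* if it is henselian and $K=K^t$.

### 1.3. Results

Let $K$ be tamely closed and let $L/K$ be a finite defectless Galois extension with group $G$. In §3 we construct a decreasing filtration by normal subgroups $G^r$, for $0<r\in\Gamma_C$. It goes from $G$ to $1$ with finitely many jumps. Put $G^{r+}=\bigcup_{s>r}G^s$.

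**Theorem A.**

1. *The group $G^r/G^{r+}$ is central in $G/G^{r+}$ and killed by $p$. There is a canonical injective homomorphism into the part of degree $-r$,*
$$\mathrm{rsw}:\mathrm{Hom}(G^r/G^{r+},\mathbb F_p)\longrightarrow(\tilde C\otimes_{\tilde K}\Omega_{\tilde K})_{-r}.$$
*The filtration and $\mathrm{rsw}$ are compatible with quotients of $G$.*
2. *Let $K'\supset K$ be tamely closed, with algebraic closure $C'\supset C$. Suppose that $LK'/K'$ is defectless, with group $G'\subset G$. Then $G'^r\subset G^r$, $G'^{r+}\subset G^{r+}$, and $\mathrm{rsw}(\chi|_{G'^r})$ is the image of $\mathrm{rsw}(\chi)$. If $\tilde C\otimes\Omega_{\tilde K}\to\tilde C'\otimes\Omega_{\tilde K'}$ is injective, then $G'^r=G^r$.*
3. *There is a tamely closed $M\supset K$, independent of $L$, such that $LM/M$ is defectless, has the same filtered Galois group as $L/K$, and has $O_{LM}$ generated over $O_M$ by one element.*

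Now let $K$ be any henselian valued field. Let $\Lambda$ be an algebraically closed field of characteristic different from $p$, and fix a nontrivial character $\psi:\mathbb F_p\to\Lambda^\times$. Let $V$ be a finite-dimensional $\Lambda$-representation of $\mathrm{Aut}(C/K)$. Assume that $P$ acts through the group $G$ of a finite defectless extension of $K^t$.

Write $V|_P=V^P\oplus\bigoplus_iW_i$ with each $W_i$ irreducible. Let $r_i$ be the largest $r$ for which $G^r$ acts nontrivially on $W_i$. By Theorem A and Schur's lemma, $G^{r_i}$ acts on $W_i$ by a character $\psi\circ\chi_i$. Put
$$\mathrm{Sw}(V)=\sum_i r_i\dim W_i,\qquad \mathrm{Rsw}(V)=\prod_i\mathrm{rsw}(\chi_i)^{\dim W_i}.$$
Then $\mathrm{Rsw}(V)$ is a nonzero element of degree $-\mathrm{Sw}(V)$ in $\tilde C\otimes\mathrm{Sym}^d_{\tilde K}\Omega_{\tilde K}$, where $d=\dim V/V^P$.

**Theorem B.** *We have $\mathrm{Rsw}(V)\in\mathrm{Sym}^d_{\tilde K}\Omega_{\tilde K}$. In particular $\mathrm{Sw}(V)\in\Gamma_K$.*

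For example, all jumps of a defectless abelian extension of $K$ lie in $\Gamma_K$. In §7 we identify our invariants with those of Abbes and Saito in the discrete case. This gives the following.

**Corollary C.** *Let $K$ be any complete discretely valued field of residue characteristic $p$, and let $V$ have finite wild monodromy. Then the Abbes–Saito Swan conductor $s$ of $V$ is an integer, and*
$$\mathrm{Rsw}(V)\in\mathfrak m_K^{-s}/\mathfrak m_K^{-s+1}\otimes_F\mathrm{Sym}^d_F\,\Omega_F(\log).$$

To my knowledge, three things here are new:

* integrality in mixed characteristic $(0,2)$ for representations of any degree;
* rationality of $\mathrm{Rsw}(V)$ for general $V$, even in the setting of [X1];
* Theorems A and B for general non-discrete valuations.

Defectlessness cannot be dropped, since the conductor ideal of a degree $p$ extension with defect is not principal [KT, §1.4]. We do not treat the non-logarithmic filtration.

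### 1.4. Inputs and credit

The proofs of Theorems A and B use three results from valuation theory.

* **(I1)** If $C$ is an algebraically closed valued field and $C(T_1,\dots,T_m)$ has the Gauss valuation, then $\sum e_if_i$ equals the degree in every finite extension of $C(T)$ [Ku, Theorem 1.1].
* **(I2)** The theory of algebraically closed nontrivially valued fields is model complete. Definable subsets of the value group are finite unions of points and intervals [HHM, §2.1].
* **(I3)** Every valued field has a maximal immediate extension. Maximal valued fields are henselian, and their finite extensions are defectless [W, §31].

The coverings in §2 are those of Abbes and Saito, with weights. The translation argument in §3 is in the spirit of [S2]. Section 5 extends Kato's theorem [K1] to non-discrete valuations by adapting Sen's proof of the Hasse–Arf theorem [Sen]. The residue field in §6 comes from [KS, §3] and is related to Borger's generic residual perfection. Where [KS] uses Epp's theorem, we pass to a maximal field.

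## 2. The covering attached to a presentation

In §§2–4, $K$ is tamely closed and $L/K$ is a defectless Galois extension of degree $n>1$ with group $G$. We write $O,\mathfrak m,k$ for the valuation ring, maximal ideal and residue field of $C$.

### 2.1. Presentations

A *presentation* of $L/K$ is a tuple $\alpha=(\alpha_1,\dots,\alpha_m)$ such that the fields $L_i=K(\alpha_1,\dots,\alpha_i)$ satisfy
$$L_m=L,\qquad n_i:=[L_i:L_{i-1}]>1,\qquad \tilde L_i=\tilde L_{i-1}[\tilde\alpha_i].$$
Since $G$ is a $p$-group, towers of degree $p$ extensions show that presentations exist. They also show that a presentation of a subextension extends to one of $L$.

The monomials $\tilde\alpha^I$ with $0\le I_i<n_i$ form a basis of $\tilde L$ over $\tilde K$. On $C[x]=C[x_1,\dots,x_m]$ define
$$w\Big(\sum c_Ix^I\Big)=\min_I v(c_I\alpha^I).$$
For $c\in L$, let $[c]\in K[x]$ be the unique polynomial of degree less than $n_i$ in each $x_i$ such that $[c](\alpha)=c$. Then $w([c])=v(c)$.

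Put $f_i=x_i^{n_i}-[\alpha_i^{n_i}]$. This polynomial involves only $x_1,\dots,x_i$, is monic in $x_i$, and has $w(f_i)=n_iv(\alpha_i)$. Successive division by $f_m,\dots,f_1$ gives, for every $h\in K[x]$,
$$h=[h(\alpha)]+\sum_i q_if_i,\qquad q_i\in K[x],\quad w(q_if_i)\ge w(h).\tag{2.1}$$
The ring $C[x]$ is free of rank $n$ over $C[f]$. The common zeros of the $f_i$ are the $n$ points $\sigma\alpha$, for $\sigma\in G$. They are therefore simple, and $K(x)/K(f)$ is separable.

The graded ring of $(K[x],w)$ is $\tilde K[x]$, and $\tilde L=\tilde K[x]/(\tilde f)$. By pure inseparability, $\tilde f_i-x_i^{n_i}$ involves only $x_1,\dots,x_{i-1}$. Using $x\mapsto\tilde\alpha$, put
$$\mathcal D=\tilde C\otimes_{\tilde K[x]}\Omega_{\tilde K[x]}=(\tilde C\otimes\Omega_{\tilde K})\oplus\bigoplus_i\tilde C\,dx_i .$$

The elements $d\tilde f_i\in\mathcal D$ are linearly independent. Indeed, let $Q=\mathrm{Frac}\,\tilde K$. The $\tilde f_i$ generate a maximal ideal $\mathfrak n$ of $Q[x]$, so they form a basis of $\mathfrak n/\mathfrak n^2$. This space injects into $\Omega_{Q[x]}\otimes Q[x]/\mathfrak n$, because every field of characteristic $p$ is formally smooth over $\mathbb F_p$.

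### 2.2. The covering

For $0\le r\in\Gamma_C$, choose $a\in C$ with $v(a)=r$. Put
$$a_i=a\alpha_i^{n_i},\qquad T_i=f_i/a_i,\qquad \omega_i=d\tilde f_i/\tilde a_i\in\mathcal D_{-r}.$$
Let $R$ be the integral closure of $O[T]$ in $C[x]$. Put $\bar R=R/\mathfrak mR$ and
$$X_r=\operatorname{Spec}\bar R\longrightarrow\mathbb A^m_k=\operatorname{Spec}k[T].$$
Changing $a$ rescales the $T_i$ and the $\omega_i$ in the same way. Evaluation at $\sigma\alpha$ defines a point $z_\sigma\in X_r(k)$ above $0$.

Let $A$ be the Gauss valuation ring of $C(T)$, and let $B$ be its integral closure in $C(x)$. Then $B$ is a localization of $R$. By (I1) and the divisibility of $\Gamma_C$, the ring $B$ is free of rank $n$ over $A$. Moreover $\bar B=B/\mathfrak mB$ is the product of the residue fields of the extensions of the Gauss valuation.

For $e\in C[x]$, let $\Phi_e(T,Y)$ be its characteristic polynomial over $C[T]$. Thus
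$$\Phi_e(0,Y)=\prod_\sigma(Y-e(\sigma\alpha)).$$
Each of the conditions $e\in R$ and $e\in B$ is equivalent to $\Phi_e\in O[T,Y]$. When they hold, $\bar\Phi_e$ is the characteristic polynomial of $\bar e$ on $\bar B$. It follows that
$$R=B\cap C[x],\qquad \mathfrak mR=\mathfrak mB\cap C[x].$$
So $\bar R\subset\bar B$ is reduced. It is finite over $k[T]$, by finiteness of integral closure.

The equations $f_i/\alpha_i^{n_i}=aT_i$ show that $x_i/\alpha_i\in R$. If $r>0$, they give inductively $(x_i/\alpha_i)^{n_i}=1$ in $\bar R$, hence $x_i/\alpha_i=1$ in $\bar R$. Therefore, for $r>0$,
$$h\in C[x],\ w(h)\ge0\quad\Longrightarrow\quad h\in R\ \text{ and }\ h\equiv h(\alpha)\pmod{\mathfrak mR}.\tag{2.2}$$

Call $r$ *good* if $\bar B$ is étale over $k(T)$.

**Lemma 2.1.** *If $r>0$ is good, then $X_r\to\mathbb A^m$ is finite étale of degree $n$, and $\sigma\mapsto z_\sigma$ is a bijection onto the fibre over $0$. Conversely, if the $z_\sigma$ are distinct, then $r$ is good.*

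*Proof.* For the converse, choose $e\in R$ taking distinct values at the $z_\sigma$. Then $\bar\Phi_e$ is separable, so $\bar B$ is étale.

Now let $r>0$ be good. Then $B$ is étale over $A$.

*Step 1: the Jacobian.* Consider the matrix
$$J=\big([\alpha_i^{-n_i}]\,x_j\,\partial f_i/\partial x_j\big)_{i,j}.$$
Its entries lie in $K[x]$ and have $w\ge0$. The derivations $\partial/\partial T_i$ preserve $B$, and $x_j/\alpha_j\in1+\mathfrak mB$. Hence $x_j^{-1}\partial x_j/\partial T_i\in\mathfrak mB$. Also $\alpha_i^{n_i}[\alpha_i^{-n_i}]\in1+\mathfrak mB$ by (2.2). So $aJ^{-1}$ has entries in $\mathfrak mB$.

Write $J(\alpha)=E_1DE_2$ with $E_1,E_2\in\mathrm{GL}_m(O_L)$ and $D$ diagonal. Put $J_0=[E_1][D][E_2]$, applying brackets entrywise. The entries of $J-J_0$ vanish at $\alpha$ and have $w\ge0$, so they lie in $aR$ by (2.1). Thus
$$\det J_0\in(1+\mathfrak mB)\det J.$$
Apply (2.2) to $\det[E_1]$, to $\det[E_2]$ and to each $[D_{ii}]/D_{ii}$. This gives $\det J_0\in(1+\mathfrak mR)\det J(\alpha)$. Therefore
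$$\delta:=\det J/\det J(\alpha)\in(1+\mathfrak mB)\cap C[x]=1+\mathfrak mR .$$

*Step 2: Taylor expansion.* Let $\epsilon=(\epsilon_1,\dots,\epsilon_m)$. The substitution $T\mapsto T+\epsilon$ extends uniquely to a $C$-algebra homomorphism $C(x)\to C(x)[[\epsilon]]$ that is the identity modulo $\epsilon$. The rings $B$ and $C[x][1/\delta]$ are formally étale over $O[T]$, so each is stable under taking Taylor coefficients. So is their intersection $R[1/\delta]$. Reducing modulo $\mathfrak m$ gives a homomorphism $\bar R\to\bar R[[\epsilon]]$.

For $t\in k^m$ put $\bar R_t=\bar R/(T-t)$. With $T=t+\epsilon$, we obtain a homomorphism of finite $k[[\epsilon]]$-algebras
$$\bar R\otimes_{k[T]}k[[\epsilon]]\longrightarrow\bar R_t[[\epsilon]].$$
It is an isomorphism modulo $\epsilon$ and its target is free. By Nakayama's lemma it is an isomorphism. Its generic fibre is étale of degree $n$, so $\bar R_t$ is étale of degree $n$ over $k$. Hence $\bar R$ is finite étale over $k[T]$.

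*Step 3: the fibre.* Choose $e\in R$ separating the $n$ points above $0$. Then $\bar\Phi_e(0,Y)$ has $n$ distinct roots. These roots are the $\bar e(z_\sigma)$, so the $z_\sigma$ are distinct. ∎

**Lemma 2.2.** *There is $b>0$ in $\Gamma_C$ such that $r$ is good exactly when $r\ge b$. The covering $X_r$ is trivial for $r>b$ and nontrivial for $r=b$.*

*Proof.* The value $0$ is not good, since for $a=1$ we have $(x_1/\alpha_1)^{n_1}=1+T_1$ in $\bar B$.

Call $e\in C[x]$ *separating* if the $e(\sigma\alpha)$ lie in $O$ and have distinct residues. Increasing $r$ by $\eta$ increases the valuation of the coefficient of $T^IY^l$ in $\Phi_e$ by $|I|\eta$. Suppose that $e$ is separating and that all coefficients with $I\ne0$ lie in $\mathfrak m$. Then $\bar\Phi_e$ has $n$ distinct roots in $k$, so $r$ is good and $X_r$ is trivial. This has three consequences.

* All large $r$ are good: take any separating $e$.
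* If $r$ is good, then every larger value is good and has trivial covering: take a separating $e\in R$.
* If $r$ is good and $X_r$ is trivial, then some smaller value is good: take a separating $e\in R$ with $\bar e$ locally constant.

It remains to show that there is a least good value. The rings $R$ and $B$ make sense over any algebraically closed valued field $C^*\supset C$, for any nonzero $a\in O_{C^*}$. For $N\in\mathbb N$, consider two first-order conditions on $a$, with parameters in $C$.

* $U_N(a)$: for some $e$ of degree at most $N$, the polynomial $\Phi_e$ is integral and $\bar\Phi_e$ is separable in $Y$.
* $U'_N(a)$: for some $e$ of degree at most $N$, the polynomial $\Phi_e$ is integral and $\bar\Phi_e$ has an irreducible factor that is inseparable in $Y$.

The algebra $\bar B$ is a product of fields and a localization of $\bar R$. So $v(a)$ is good if and only if some $U_N(a)$ holds. It is not good if and only if some $U'_N(a)$ holds. By compactness, a single $U_N$ defines goodness over every $C^*$. By (I2), the set of good values has an infimum $b\in\Gamma_C$, and all values greater than $b$ are good over every $C^*$.

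Take $C^*$ with value group $\Gamma_C\times\mathbb Q$, ordered lexicographically. Take $a$ of value $(b,1)$, and $e$ witnessing $U_N(a)$. Coarsen the valuation of $C^*$ by projecting to $\Gamma_C$. The coarsened valuation still extends that of $C$, and it gives $a$ the value $b$. Integral elements stay integral and units stay units, so $e$ is still a witness. By model completeness, $b$ is good over $C$. ∎

### 2.3. Galois action and substitutions

The group $\mathrm{Aut}(C/K)$ acts on the coefficients of $C[x]$. It acts trivially on $\tilde C$, so it multiplies each $T_i$ by an element of $1+\mathfrak m$. It therefore acts on $X_r$ over $\mathbb A^m$, with $\gamma z_\tau=z_{\gamma\tau}$. A morphism between finite étale coverings of $\mathbb A^m$ is determined by its effect on one fibre. Hence for $r\ge b$ the action factors through $G$ and makes $X_r$ a $G$-torsor.

Let $K'\supset K$ be tamely closed, with algebraic closure $C'\supset C$. Let $L'/K'$ be a nontrivial defectless Galois extension with presentation $\alpha'$. Primes denote the objects attached to $\alpha'$.

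**Lemma 2.3.** *Let $r>0$. Let $h_1,\dots,h_m\in K'[x']$ satisfy $w'(h_i)\ge v(\alpha_i)$. Suppose that $\beta=h(\alpha')$ satisfies $v(T_i(\beta))\ge0$ for all $i$. Then $\tilde\beta=\tilde\alpha$, and $x\mapsto h$ induces a Galois-equivariant morphism $X'_r\to X_r$. It lies over the map*
$$T_i\longmapsto\overline{T_i(\beta)}+\sum_j\lambda_{ij}T'_j,$$
*where the $\lambda_{ij}\in k'$ are determined by $\tilde h^*\omega_i=\sum_j\lambda_{ij}\omega'_j$.*

*Proof.* Evaluation at $\beta$ maps $R$ to $O'$, so $\tilde\beta=\tilde\alpha$ by (2.2). In particular $\tilde h^*:\mathcal D\to\mathcal D'$ is defined. By (2.1),
$$f_i(h)=[f_i(\beta)]'+\sum_jq_{ij}f'_j,\qquad w'(q_{ij}f'_j)\ge w(f_i).$$
Divide by $a_i$ and apply (2.2). We find that $T_i(h)$ lies in $R'$ and reduces to the stated expression, with $\lambda_{ij}$ the residue of $q_{ij}(\alpha')a'_j/a_i$. So the substitution maps $R$ into $R'$. It is equivariant because $h$ has coefficients in $K'$.

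Finally, take the component of degree $w(f_i)$ in the displayed identity. The term $[f_i(\beta)]'$ does not contribute, since $r>0$. Differentiating and evaluating at $\tilde\alpha'$ gives the formula for $\tilde h^*\omega_i$. It determines the $\lambda_{ij}$ because the $\omega'_j$ are independent. ∎

In the special case $\alpha'=\alpha$, $f'=f$ and $h=[\beta]'$, we have $\tilde h=x$. The map on the base is then translation by $\overline{T(\beta)}$.

## 3. The filtration and the refined Swan conductor

For $r\ge b$, let $X_r^0$ be the connected component of $z_1$ and let $Z_r\subset G$ be its stabilizer. By Lemma 2.2, $Z_r=1$ for $r>b$, and $Z:=Z_b\ne1$.

**Proposition 3.1.** *The group $Z_r$ is central and killed by $p$. For each $\chi\in\mathrm{Hom}(Z_r,\mathbb F_p)$ there is a unique linear form $\ell_\chi=\sum\ell_iT_i$ for which some function $y$ on $X_r^0$ satisfies*
$$y^p-y=\ell_\chi,\qquad y(z_\sigma)=\chi(\sigma)\quad(\sigma\in Z_r).$$
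*The map $\chi\mapsto\ell_\chi$ is additive and injective.*

*Proof.* *Centrality.* Lemma 2.3 with $h=[\sigma\alpha]$ gives an endomorphism of the covering $X_r$ that sends $z_\tau$ to $z_{\tau\sigma}$. So the monodromy action on the fibre $G$ commutes with both left and right translations. It is therefore given by central elements, and $Z_r$ is central. Let $\mu\in H^1(\mathbb A^m_k,Z_r)$ be the class of $X_r^0$.

*Invariance under translation.* Let $C_1$ be an algebraic closure of $C(t_1,\dots,t_m)$, with an extension of the Gauss valuation. Put $u_i=a_it_i$. Let $K_1\subset C_1$ be the maximal tame extension of the henselization of $K(u)$.

The valuation on $K(u)$ is monomial, so $\tilde K_1$ is separable over $\tilde K$. It is thus linearly disjoint from $\tilde L$. Hence $LK_1/K_1$ is defectless with group $G$, with presentation $\alpha$ and the same equations $f$.

Let $\beta\in C_1^m$ solve $f(\beta)=u$. It is separable over $K(u)$. We claim that $\beta\in(LK_1)^m$.

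Choose $e\in R$ with $\bar\Phi_e$ separable. The values of $e$ at the $n$ solutions of $f=u$ have distinct residues. Let $\gamma\in\mathrm{Aut}(C_1/LK_1)$. It acts trivially on the residue field of $C_1$. It also acts trivially on $\bar R$, because it fixes $L$. So, modulo the maximal ideal,
$$e(\gamma\beta)\equiv(\gamma e)(\gamma\beta)=\gamma(e(\beta))\equiv e(\beta).$$
Thus $\gamma\beta=\beta$, which proves the claim.

Apply Lemma 2.3 to $LK_1/K_1$ twice, with $h=x$ and with $h=[\beta]$. The first morphism and Lemma 2.1 show that $r$ is good for $LK_1/K_1$. The two morphisms then identify the $G$-torsor of $LK_1/K_1$ with the base change of $X_r$, and also with its translate by the generic point $\bar t$. Since $Z_r$ is central, $\mu$ is invariant under this translation.

*Linearity.* Consider the class $\mathrm{add}^*\mu-\mathrm{pr}_1^*\mu-\mathrm{pr}_2^*\mu$ on $\mathbb A^m\times\mathbb A^m$. It vanishes on the geometric generic fibre of $\mathrm{pr}_2$ and on the section $0\times\mathbb A^m$. So it vanishes on the generic fibre, and then everywhere by normality:
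$$\mathrm{add}^*\mu=\mathrm{pr}_1^*\mu+\mathrm{pr}_2^*\mu.\tag{3.1}$$
It follows that $p\mu$ is the pullback of $\mu$ by multiplication by $p$, which is zero. Since $X_r^0$ is connected, $Z_r$ is killed by $p$.

By (3.1), $\chi(\mu)$ is the Artin–Schreier class of a polynomial $\sum_i\phi_i(T_i)$. We may assume that no $\phi_i$ has a monomial of degree divisible by $p$. Again by (3.1), $\phi_i(S+S')-\phi_i(S)-\phi_i(S')$ has the form $g^p-g$. If $\deg\phi_i>1$, this polynomial has total degree $\deg\phi_i$, which is prime to $p$. That is impossible, so every $\phi_i$ is linear. This gives $\ell_\chi$ and $y$.

Any $y$ as in the statement satisfies $y\circ\sigma=y+\chi(\sigma)$, by connectedness. So $\ell_\chi$ represents $\chi(\mu)$. It is unique because no nonzero linear form equals $g^p-g$. Additivity follows from uniqueness. If $\ell_\chi=0$, then $y$ is constant and $\chi=0$. ∎

Define
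$$\mathrm{rsw}(\chi)=-\sum_i\ell_i\omega_i\in\mathcal D_{-r}.$$
This is additive and injective in $\chi$.

**Functoriality.** In Lemma 2.3, suppose that $h(\alpha')=\alpha$, so that $L\subset L'$. The morphism then sends $z'_\sigma$ to $z_{\sigma|L}$. If $r$ is good for both presentations, restriction maps $Z'_r$ into $Z_r$. Pulling back $y$ gives
$$\mathrm{rsw}(\chi\circ\mathrm{res})=\tilde h^*\,\mathrm{rsw}(\chi).\tag{3.2}$$
We draw three conclusions.

**(a) There are no $dx_j$ terms.** Take $K'=K$ and $\alpha'=\alpha$. Put $h_j=x_j+[\alpha_j\alpha_1^{-n_1}]f_1$, and $h_i=x_i$ for $i\ne j$. Then $\tilde h^*$ adds a nonzero multiple of $d\tilde f_1$ to $dx_j$ and fixes the other summands of $\mathcal D$. By (3.2), the coefficient of $dx_j$ in $\mathrm{rsw}(\chi)$ vanishes. Hence $\mathrm{rsw}(\chi)\in\tilde C\otimes\Omega_{\tilde K}$. On this submodule, every $\tilde h^*$ is the natural map.

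**(b) Base change.** Take $L'=LK'$ and $h=[\alpha]'$. If the $z_\sigma$ are distinct, so are the $z'_\sigma$. Thus $b'\le b$. Taking $K'=K$, we see that $b=b(L/K)$, $Z$ and $\mathrm{rsw}$ do not depend on the presentation.

**(c) Quotients.** Let $H\ne G$ be a normal subgroup. Choose $\alpha$ extending a presentation $(\alpha_1,\dots,\alpha_l)$ of $L^H$, and let $r$ be good for $L$.

Every extension of the Gauss valuation of $C(T_1,\dots,T_l)$ to $C(x_1,\dots,x_l)$ extends to a valuation of $C(x)$ above the Gauss valuation of $C(T)$. Its residue field therefore lies in a separable extension of $k(T_1,\dots,T_l)$. So $r$ is good for $L^H$.

The map $X_r(L)\to X_r(L^H)\times\mathbb A^{m-l}$ of finite étale coverings sends components onto components. So $Z_r(L)$ maps onto $Z_r(L^H)$. With the convention $b(K/K)=0$, we obtain
$$b(L^H/K)\le b(L/K),\quad\text{with strict inequality if and only if } Z\subset H.\tag{3.3}$$

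**Definition.** $G^r$ is the smallest normal subgroup $H$ such that $b(L^H/K)<r$.

This subgroup exists by induction on $|G|$. If $r>b$, it is trivial. If $r\le b$, every such $H$ contains $Z$ by (3.3), and we pass to $G/Z$.

*Proof of Theorem A(1) and (2).* By (3.3), a normal subgroup $H$ contains $G^r$ if and only if $b(L^H/K)<r$. It contains $G^{r+}$ if and only if $b(L^H/K)\le r$. This gives compatibility with quotients. It also shows that a nontrivial $G^r/G^{r+}$ is the group $Z$ of the field $E=L^{G^{r+}}$, and that $b(E/K)=r$. We define $\mathrm{rsw}$ using $E$. Part (1) now follows from Proposition 3.1, (a) and (3.2).

In (2), the inclusions follow from (b). The formula for $\mathrm{rsw}$ follows from (3.2) if $E\not\subset K'$. If $E\subset K'$, both sides are zero, because the forms $d\tilde f_i$ for $E$ map to zero in $\tilde C\otimes\Omega_{\tilde E}$.

Suppose that the map on differentials is injective. Then every nonzero $\chi$ stays nonzero on $G'^r$, so $G^r=G'^rG^{r+}$. Descending induction over the jumps gives $G'^r=G^r$. ∎

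## 4. Extensions with one generator

Suppose that $L/K$ has a presentation consisting of one element $\alpha$. Put $u=\tilde\alpha^n\in\tilde K$. For $\sigma\ne1$, let $j(\sigma)\in\tilde L$ be the initial form of $\sigma\alpha/\alpha-1$. It has positive degree. Put $j(1)=0$, of degree $\infty$.

We have $\sigma\tau\alpha-\alpha=\sigma(\tau\alpha-\alpha)+(\sigma\alpha-\alpha)$, and $G$ acts trivially on $\tilde L$. So each set $\{\sigma:\deg j(\sigma)\ge\rho\}$ is a subgroup, and
$$j(\sigma\tau)=j(\sigma)\ \text{ if }\deg j(\tau)>\deg j(\sigma),\qquad j(\sigma^l)=l\,j(\sigma)\ \text{ if }p\nmid l.\tag{4.1}$$

**Lemma 4.1.** *Let $\rho=\max_{\sigma\ne1}\deg j(\sigma)$. Then $Z=\{\sigma:\deg j(\sigma)\ge\rho\}$. If $Z=\langle\zeta\rangle$ has order $p$ and $\chi(\zeta)=1$, then*
$$\mathrm{rsw}(\chi)=\frac{d\log u}{\theta},\qquad\text{where }\ \theta=j(\zeta)^p\prod_{\sigma\notin Z}j(\sigma).\tag{4.2}$$

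*Proof.* Let $Z'=\{\sigma:\deg j(\sigma)\ge\rho\}$. The map $j$ is additive and injective on $Z'$. Choose $c$ with $v(c)=\rho$, and substitute $x=\alpha(1+cY)$ in $f=\prod_\sigma(x-\sigma\alpha)$. For the Gauss valuation in $Y$, the initial form of $f$ is
$$u\prod_{\sigma\notin Z'}j(\sigma)\prod_{\sigma\in Z'}(\tilde cY-j(\sigma)).$$

Put $r=\sum_{\sigma\in G}\min(\rho,\deg j(\sigma))$. Then $T$ becomes a polynomial in $O[Y]$ whose reduction is additive and separable of degree $|Z'|$. The Gauss valuation in $Y$ and its Galois conjugates give $n/|Z'|$ distinct extensions of the Gauss valuation in $T$. Each has separable residue extension of degree $|Z'|$. So $r$ is good, $X_r^0=\operatorname{Spec}k[Y]$, and $Z_r=Z'\ne1$. Hence $r=b$ and $Z=Z'$.

If $Z=\langle\zeta\rangle$ has order $p$, take $c=\zeta\alpha/\alpha-1$. The initial form above becomes $u\theta(Y^p-Y)$, and $Y(z_\zeta)=1$. Therefore $\mathrm{rsw}(\chi)=-d\tilde f/(u\theta)$. Since $\tilde f=x^n-u$, this is (4.2). ∎

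## 5. Test fields

A *test field* is a tamely closed field $M$ such that:

* its value group is divisible;
* its residue field $F_M$ satisfies $[F_M:F_M^p]=p$;
* all its finite extensions are defectless.

Finite extensions of test fields are test fields.

Let $N/M$ be Galois of degree $n>1$, with group $G$. The residue field of $N$ is $F_M^{1/n}$, the only purely inseparable extension of degree $n$. Writing $\tilde N^{q}$ for the subring of $q$-th powers, we get $\tilde M=\tilde N^n$.

Call $\alpha\in N^\times$ a *generator* if $\tilde\alpha\notin\tilde N^p$. Then $\tilde N^{p^l}=\tilde M[\tilde\alpha^{p^l}]$ whenever $p^l\le n$. In particular $\alpha$ is a presentation, and §4 applies.

Let $x\in N^\times$, and write $x=\sum_{\mu<n}c_\mu\alpha^\mu$ with $c_\mu\in M$. Then
$$\sigma x-x=\sum_\mu c_\mu\alpha^\mu\big((\sigma\alpha/\alpha)^\mu-1\big),$$
and so
$$v(\sigma x-x)\ge v(x)+\deg j(\sigma).\tag{5.1}$$
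The component of $\sigma x-x$ in that degree is $j(\sigma)\,\partial\tilde x$. Here $\partial$ is the $\tilde M$-linear map $\tilde\alpha^\mu\mapsto\mu\tilde\alpha^\mu$, whose kernel is $\tilde N^p$.

Thus replacing $\alpha$ by another generator $x$ multiplies all $j(\sigma)$ by the same factor $\partial\tilde x/\tilde x$. Taking for $x$ a conjugate of $\alpha$ shows that $j$ is a class function.

The next lemma is the analogue of Tate's formula for quotients in classical ramification theory.

**Lemma 5.1.** *Let $H\ne G$ be a normal subgroup. Define $j_{G/H}$ using the generator $\alpha_H=\prod_{h\in H}h\alpha$ of $N^H$. Then, for $\sigma\notin H$,*
$$\prod_{h\in H}j(\sigma h)=j_{G/H}(\sigma H)\in\tilde N^{|H|}.$$

*Proof.* Put $q=|H|$. The graded ring of $N^H$ is $\tilde N^q$, and $\tilde\alpha_H=\tilde\alpha^q$. So $\alpha_H$ is a generator.

Write $\prod_h(Y-h\alpha)=\sum_lc_lY^l$. Its initial form is $Y^q-\tilde\alpha^q$, so $v(c_l\alpha^l)>qv(\alpha)$ for $0<l<q$. Also $c_0=(-1)^q\alpha_H$. We have
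$$\prod_h(\alpha-\sigma h\alpha)=\sum_{l<q}(\sigma c_l-c_l)\alpha^l .$$
By (5.1) for $N^H/M$, the term $l=0$ has strictly smaller valuation than the others. Comparing initial forms gives the result. ∎

**Lemma 5.2.** *If $i\ge1$ and $\sigma^{p^i}\ne1$, then $j(\sigma^{p^i})/j(\sigma^{p^{i-1}})\in\tilde N^{p^i}$.*

*Proof.* We use induction on $i$, for all $\sigma$ at once. Write $j_l=j(\sigma^{p^l})$. The ratios of the $j_l$ do not depend on the generator.

By induction applied to $\sigma^p$, or trivially if $i=1$, we have $j_{i-1}/j_i\in\tilde N^{p^{i-1}}$. Suppose that this ratio is not in $\tilde N^{p^i}$. Then we may choose the generator so that
$$\tilde\alpha^{p^{i-1}}=j_{i-1}/j_i .$$

For $l<i$, let $E_l$ be the $\tilde M$-span of the $\tilde\alpha^\mu$ with $0<\mu<n$ and $\mathrm{ord}_p\,\mu=l$. Then $\tilde N^{p^l}=E_l\oplus\tilde N^{p^{l+1}}$. By induction, $\tilde N^{p^l}j_{l-1}=\tilde N^{p^l}j_l$ for $1\le l<i$. Hence
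$$\tilde N=E_0j_0\oplus\dots\oplus E_{i-1}j_{i-1}\oplus\tilde N^{p^i}j_{i-1}.\tag{5.2}$$

For $0\le\mu<n$, put $x_\mu=\prod_{0\le s<\mu}\sigma^s\alpha$. Then $\tilde x_\mu=\tilde\alpha^\mu$ and $\sigma x_\mu/x_\mu=\sigma^\mu\alpha/\alpha$. If $\mathrm{ord}_p\,\mu=l<i$, the initial form of $(\sigma-1)x_\mu$ lies in $\mathbb F_p^\times\,\tilde\alpha^\mu j_l$. By (5.2), these initial forms together with $j_{i-1}$ are linearly independent over $\tilde M$.

Now put
$$z=\prod_{0\le s<p^{i-1}}\sigma^{ps}\alpha,\qquad x=z+\sigma z+\dots+\sigma^{p-1}z .$$
The $p$ summands have the same initial form, so $v(x)>v(z)$. Moreover $(\sigma-1)x=(\sigma^p-1)z$ has initial form $\tilde\alpha^{p^{i-1}}j_i=j_{i-1}$.

Write $x=\sum c_\mu x_\mu$ with $c_\mu\in M$. The $\tilde x_\mu$ form a basis, so every term has valuation greater than $v(z)$. If $p^i\mid\mu$, it follows that
$$v\big((\sigma-1)c_\mu x_\mu\big)>v(z)+\deg j_i=\deg j_{i-1}.$$
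So $j_{i-1}$ is the initial form of $\sum_{p^i\nmid\mu}c_\mu(\sigma-1)x_\mu$. This contradicts the linear independence above. ∎

Let $\Sigma$ be the group of nonzero homogeneous elements of $\tilde N$ modulo torsion, written additively. It embeds in $\mathbb C\otimes\Sigma$. Torsion elements have order prime to $p$. So a nonzero homogeneous element lies in $\tilde M=\tilde N^n$ if and only if its class lies in $n\Sigma$.

For a complex character $\phi$ of $G$, put
$$S_G(\phi)=\sum_{\sigma\ne1}(\phi(1)-\phi(\sigma))\,j(\sigma)\in\mathbb C\otimes\Sigma .$$

**Proposition 5.3.** *We have $S_G(\phi)\in n\Sigma$.*

*Proof.* We use induction on $n$, over all test fields and generators. We may assume that $\phi$ is irreducible and nontrivial.

*Suppose that $\phi$ has kernel $H\ne1$.* Lemma 5.1 gives $S_G(\phi)=S_{G/H}(\phi)$. The group $\Sigma$ for $N^H$ is $|H|\Sigma$. By induction, $S_{G/H}(\phi)\in|G/H|\cdot|H|\Sigma$.

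*Suppose that $\phi(1)>1$.* Since $G$ is a $p$-group, $\phi$ is induced from a character $\phi'$ of a normal subgroup $H$ of index $p$. Since $j$ is a class function,
$$S_G(\phi)=p\Big(S_H(\phi')+\phi'(1)\sum_{\sigma\notin H}j(\sigma)\Big).$$
The first term in parentheses lies in $|H|\Sigma$ by induction for $N/N^H$. The second does by Lemma 5.1.

*Suppose that $\phi$ is faithful of degree one.* Then $G=\langle\sigma\rangle$ has order $p^s$. By (4.1), all elements of order $p^{s-l}$ have the same class $j_l\in\Sigma$. The sum of $1-\phi$ over these elements is $p^{s-l}-p^{s-l-1}$ if $l<s-1$, and $p$ if $l=s-1$. Therefore
$$S_G(\phi)=p^sj_0+\sum_{l=1}^{s-1}p^{s-l}(j_l-j_{l-1}).$$
This lies in $p^s\Sigma$ by Lemma 5.2. ∎

**Corollary 5.4.** *If $G$ has a faithful irreducible complex character $\phi$ of degree $q$, then $Z$ has order $p$ and $\theta^q\in\tilde M$.*

*Proof.* The centre of $G$ is cyclic, so $Z$ has order $p$. The sum of $\phi$ over each coset of $Z$ is zero. By (4.1), $j$ is constant on each coset other than $Z$, and its class is constant on $Z\setminus\{1\}$. Hence
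$$S_G(\phi)=q\Big(p\,j(\zeta)+\sum_{\sigma\notin Z}j(\sigma)\Big).$$
This is the class of $\theta^q$. Apply Proposition 5.3. ∎

## 6. The generic test field and the proof of Theorem B

Let $K$ be tamely closed. Put $\Gamma=\Gamma_C$ and $Q=\mathrm{Frac}\,\tilde K$. Choose homogeneous elements $s_\nu\in\tilde K$ such that the $ds_\nu$ form a basis of $\Omega_{\tilde K}$. Then $(s_\nu)$ is a $p$-basis of $Q$.

Take indeterminates $t$ and $\xi_\nu$. The elements $t$, $\xi_\nu$ and $s_\nu-t\xi_\nu$ form a $p$-basis of $Q(t,\xi)$. Adjoin all $p$-power roots of the $\xi_\nu$ and of the $s_\nu-t\xi_\nu$. Let $F^\dagger$ be a separable closure of the resulting field. It has $p$-basis $\{t\}$, and in $\Omega_{F^\dagger}$ we have
$$d\xi_\nu=0,\qquad ds_\nu=\xi_\nu\,dt.\tag{6.1}$$

On the group algebra $K[\tau^\gamma:\gamma\in\Gamma]$, put
$$v\Big(\sum c_\gamma\tau^\gamma\Big)=\min_\gamma\,(v(c_\gamma)+\gamma).$$
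The associated graded ring is the domain $\tilde K[\tau^\Gamma]$, so this is a valuation. Its degree zero part is identified with $\tilde K$ by $\tilde c\mapsto\tilde c\,\tau^{-v(c)}$. Hence the fraction field has value group $\Gamma$ and residue field $Q$.

Extend this valued field so that the residue field becomes $F^\dagger$ and the value group stays $\Gamma$. This is done by successive Gauss extensions and lifts of minimal polynomials. Let $M$ be a maximal immediate extension of the result.

By (I3), $M$ is a test field. We have $\tilde M=F^\dagger[\tau^\Gamma]$. Each $\tau^\gamma$ is a $p$-th power, so $\Omega_{\tilde M}=\tilde M\,dt$.

Let $C'\supset C$ be an algebraic closure of $M$. Let
$$\iota:\tilde C'=\overline{F^\dagger}[\tau^\Gamma]\longrightarrow\overline{F^\dagger}$$
send every $\tau^\gamma$ to $1$. On $\tilde K$ it is the inclusion into $Q$. Since $\tilde C$ is purely inseparable over $\tilde K$, the map $\iota$ embeds $\tilde C$ into the perfect closure of $Q$. By (6.1), the map $\tilde C\otimes\Omega_{\tilde K}\to\tilde C'\otimes\Omega_{\tilde M}$ satisfies
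$$\sum_\nu c_\nu\,ds_\nu\longmapsto c\,dt,\qquad \iota(c)=\sum_\nu\iota(c_\nu)\,\xi_\nu.\tag{6.2}$$
It is injective, because the $\xi_\nu$ are algebraically independent over $Q$.

*Proof of Theorem A(3).* Apply Theorem A(2) to $M$. By §5, $O_{LM}=O_M[\alpha]$ for any generator $\alpha$ that is a unit. ∎

**Proposition 6.1.** *Let $L/K$ be a nontrivial defectless Galois extension whose group has a faithful irreducible complex character of degree $q$. Then $\mathrm{rsw}(\chi)^q\in\mathrm{Sym}^q_{\tilde K}\Omega_{\tilde K}$ for every $\chi\in\mathrm{Hom}(Z,\mathbb F_p)$.*

*Proof.* We may assume that $\chi\ne0$. Write $\mathrm{rsw}(\chi)=\sum c_\nu\,ds_\nu$, a finite sum with homogeneous $c_\nu\in\tilde C$. Since $q$ is a power of $p$, it suffices to show that $c_\nu^q\in\tilde K$ for all $\nu$.

Let $c\,dt$ be the image of $\mathrm{rsw}(\chi)$. By Theorem A and (4.2) for $LM/M$, we have $c\,dt=d\log u/\theta$ with $u\in\tilde M$. Corollary 5.4 gives $c^q\in\tilde M$. Omitting $\iota$ from the notation, (6.2) yields
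$$\Big(\sum_\nu c_\nu\xi_\nu\Big)^q\in F^\dagger .$$

Let $q'$ be the least power of $p$ such that all $g_\nu:=c_\nu^{q'}$ lie in $Q$. Suppose that $q'>q$. Then $\sum_\nu g_\nu\xi_\nu^{q'}$ is a $p$-th power in $F^\dagger$, so its differential vanishes. By (6.1),
$$\sum_{\lambda,\nu}\frac{\partial g_\nu}{\partial s_\lambda}\,\xi_\lambda\,\xi_\nu^{q'}=0 .$$
Since $q'\ge2$, the monomials $\xi_\lambda\xi_\nu^{q'}$ are pairwise distinct. So $dg_\nu=0$ in $\Omega_Q$, and $g_\nu\in Q^p$, for every $\nu$. This contradicts the minimality of $q'$.

Hence $c_\nu^q\in Q$. A homogeneous element of $\tilde C$ that lies in $\mathrm{Frac}\,\tilde K$ lies in $\tilde K$: clear denominators and compare homogeneous components. ∎

*Proof of Theorem B.* Each $W_i$ is a faithful irreducible representation of the Galois group of a defectless extension of $K^t$. This group is a $p$-group and $\operatorname{char}\Lambda\ne p$. So it also has a faithful irreducible complex representation of dimension $\dim W_i$. Proposition 6.1 over $K^t$ gives
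$$\mathrm{Rsw}(V)\in\mathrm{Sym}^d_{\tilde K^t}\Omega_{\tilde K^t}=\tilde K^t\otimes_{\tilde K}\mathrm{Sym}^d_{\tilde K}\Omega_{\tilde K}.$$

The map $\mathrm{rsw}$ does not depend on the presentation, so it is equivariant for $\mathrm{Aut}(C/K)$ by transport of structure. This group permutes the isomorphism classes of the $W_i$ and preserves their multiplicities. Hence $\mathrm{Rsw}(V)$ is invariant.

The invariants of $\tilde K^t$ are $\tilde K$, and $\mathrm{Sym}^d_{\tilde K}\Omega_{\tilde K}$ is free. So $\mathrm{Rsw}(V)\in\mathrm{Sym}^d_{\tilde K}\Omega_{\tilde K}$. This module is $\Gamma_K$-graded, and $\mathrm{Rsw}(V)$ is nonzero of degree $-\mathrm{Sw}(V)$. Therefore $\mathrm{Sw}(V)\in\Gamma_K$. ∎

## 7. Discrete valuations

Let $K$ be a complete discretely valued field with residue field $F$. We index all filtrations using the valuation that extends the normalized valuation of $K$.

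**Proposition 7.1.**

1. *The filtration of Theorem A on the finite quotients of $P$ is the logarithmic filtration of Abbes and Saito.*
2. *Suppose that $F$ is finitely generated over a perfect field, as in [S1, S2]. Then $\mathrm{rsw}$ is Saito's refined Swan conductor, up to the sign convention.*

*Proof.* (1) Both filtrations are compatible with quotients and unchanged by tame base change [AS, Proposition 3.15]. So it suffices to compare their last jumps for a finite Galois extension $L/K$ with $\tilde L/\tilde K$ purely inseparable.

We use the description in [KS, 4.1–4.2]. If $e=e(L/K)>1$, one first replaces $K$ by the henselization $K_e$ of $K(t)$ for the monomial valuation with $v(t)=1/e$. The ramification index then becomes one. Next one embeds $\operatorname{Spec}O_L$ in a smooth scheme and forms the geometric closed fibre of the normalized dilatation of level $r$. The logarithmic ramification is bounded by $r$ exactly when the $[L:K]$ geometric points specialize to distinct connected components of this fibre.

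The ring $\tilde K_e$ is separable over $\tilde K$. By Theorem A(2), passing to $K_e$ does not change our filtration. So we may assume that $e=1$.

Choose a presentation consisting of units of $L$. Then $O_L=O_K[x]/(f)$. For this embedding in $\mathbb A^m$, the fibre just described is $X_r$. By Lemmas 2.1 and 2.2, the $z_\sigma$ lie in distinct components exactly when $r>b$.

(2) We follow the reduction used in [KS] for characters of degree one. After a finite tame extension and passage to a quotient, we may assume that $L/K$ is totally wildly ramified and that $\chi$ is a nonzero character of a group $Z$ of order $p$.

We use two properties of Saito's map. It commutes with extensions of discretely valued fields [KS, §4]. When $e=1$ and the residue extension is purely inseparable and monogenic, it is given up to sign by (4.2) [Hu, Theorem 5.9; KS, §4]. To compare the formulas, note that $u\theta$ is the initial form of $f'(\alpha)(\alpha-\zeta\alpha)$.

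By [KS, Theorem 3.1], there is a discretely valued extension $K'/K$ with $e(LK'/K')=1$ whose residue field $F'$ is a function field in one variable over a perfect field. In their construction, a basis of $\Omega_F(\log)$ maps to forms $\xi_\nu\,dt$ with the $\xi_\nu$ algebraically independent over $F$. Hence
$$\bar F\otimes\Omega_F(\log)\longrightarrow\bar F'\otimes\Omega_{F'}(\log)$$
is injective. By Theorem A(2), $LK'/K'$ is still totally wildly ramified with the same filtered group. The two refined conductors agree over $K'$ by (4.2). By injectivity, they agree over $K$. ∎

Corollary C follows from Theorem B and Proposition 7.1(1). Part (2) serves only to identify $\mathrm{Rsw}(V)$ with the product of Saito's refined Swan conductors.
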